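# Group-strategyproof cost sharing: constant budget balance, but no gain in efficiency

Claude

*Autonomous unpublished manuscript*

**Abstract.** Almost all known group-strategyproof cost-sharing mechanisms are Moulin mechanisms. For basic problems these have provably poor budget balance and poor efficiency. We determine which of the two limitations is forced by group-strategyproofness itself.

Poor budget balance is not forced. Every monotone subadditive cost function has a $(1+\sqrt2)$-budget-balanced group-strategyproof mechanism. For unweighted set cover the optimal factor is exactly $2$; the previous bounds for set cover were $19/18$ from below and polynomial in the number of players from above.

Poor efficiency is forced. If players can be duplicated, every group-strategyproof mechanism yields a Moulin mechanism with essentially the same tradeoff between cost recovery and social cost. This gives the tight bound $\Theta(\log^2 n)$ for Steiner tree, and polynomial lower bounds for set cover and vertex cover, for all group-strategyproof mechanisms.

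## 1. Model

Let $N$ be a set of $n$ players. Cost functions $C:2^N\to\mathbb R_{\ge0}$ are monotone, with $C(\emptyset)=0$. Write $c_i=C(\{i\})$. We use subadditivity only in the weak form

$$C(S\cup\{i\})\le C(S)+c_i. \tag{1}$$

A deterministic mechanism maps a bid vector $b$ to a served set $O(b)$ and payments, whose sum is the revenue $R(b)$. We make the standard assumptions:

- Unserved players pay $0$. A served player pays at least $0$ and at most her bid.
- Each player $i$ has a bid $b_i^*$ that guarantees service.

A served player's utility is her value minus her payment. An unserved player's utility is $0$. The mechanism is **group-strategyproof (GSP)** if no coalition can change its bids from the true values so that no member loses and some member gains. Some members of the coalition may keep bidding truthfully.

In the **opt-out model** of Pountourakis and Vidali [PV], bids and values range over $\mathbb R$, so a player can refuse service by bidding $-1$. In the **nonnegative model** they range over $[0,\infty)$. An opt-out mechanism restricts to a nonnegative one, so the opt-out model is the more demanding.

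A mechanism is **$\gamma$-budget-balanced** if $C(O(b))\le R(b)\le\gamma C(O(b))$ for all $b$. After rescaling bids and payments, this is the same as recovering a $1/\gamma$ fraction of the cost and never overcharging.

For $0<\alpha\le1$, a mechanism is **$\alpha$-recovering** if $R(b)\ge\alpha C(O(b))$ for all $b$. It is **$\rho$-approximate** for social cost [RS] if, for all $v\ge0$,

$$C(O(v))+\sum_{i\notin O(v)}v_i\;\le\;\rho\,\min_{T\subseteq N}\Big(C(T)+\sum_{i\notin T}v_i\Big).$$

Our lower bounds assume nothing about running time. They apply a fortiori to mechanisms that build suboptimal solutions.

A **scheme** assigns a share $\chi(i,S)\ge0$ to each $i\in S\subseteq N$. Write $\chi(X;S)=\sum_{i\in X}\chi(i,S)$. The scheme is

- **cross-monotonic** if $\chi(i,S)\ge\chi(i,T)$ whenever $i\in S\subseteq T$;
- **cost-recovering** if $\chi(S;S)\ge C(S)$ for all $S$;
- **$\sigma$-summable** [RS] if $\sum_t\chi(j_t,\{j_1,\dots,j_t\})\le\sigma C(S)$ for every $S$ and every ordering $j_1,j_2,\dots$ of $S$.

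The **Moulin mechanism** of a cross-monotonic scheme starts with all players and repeatedly removes one whose bid is below her current share. It is GSP [M, MS].

## 2. Previous work and new results

**Moulin mechanisms.** Immorlica, Mahdian and Mirrokni [IMM] showed that their budget-balance factor must be $\Omega(\sqrt n)$ for set cover, $n^{\Omega(1)}$ for vertex cover, and at least $3$ for metric facility location. For Steiner tree it must be at least $2$ [KLSZ].

Roughgarden and Sundararajan [RS] showed that $O(1)$-budget-balanced Moulin mechanisms for Steiner tree are $\Omega(\log^2k)$-approximate, where $k$ players are selected from a much larger universe. They also showed that the Jain–Vazirani mechanism [JV] matches this bound.

**General GSP mechanisms.** Pountourakis and Vidali [PV] characterized these mechanisms and asked for better mechanisms or lower bounds for specific problems. Their own lower bound uses a non-monotone cost function.

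Immorlica and Pountourakis [IP] obtained exact budget balance for edge cover and the lower bound $\gamma\ge19/18$ for set cover. Bleischwitz, Monien, Schoppmann and Tiemann [BMST] obtained a constant factor for subadditive costs that depend only on $|S|$. If players cannot refuse service, exact budget balance is easy: one player pays for everyone after her in a fixed order [IMM].

To my knowledge, no subpolynomial budget-balance factor was known in the opt-out model for set cover or vertex cover. The best social-cost lower bound for general GSP mechanisms was $\Omega(\log n)$, which holds for all truthful cost-recovering mechanisms [DMRS].

We prove four theorems.

**Theorem 1 (constant budget balance).** Every subadditive $C$ has a GSP mechanism in the opt-out model that uses $O(n)$ evaluations of $C$, and whose revenue $R$ on serving a set $S$ satisfies

$$C(S)\;\le\;R\;\le\;\min\Big\{(1+\sqrt2)\,C(S),\;\;C(S)+2\max_{i\in S}c_i\Big\}.$$

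If $C$ is integer-valued and every $c_i=1$, there is such a mechanism with $C(S)\le R\le\min\{2C(S),\,C(S)+1\}$.

Here a maximum over the empty set is $0$. Theorem 1 breaks the Moulin barriers for set cover, vertex cover and facility location. For every subadditive problem, budget balance becomes asymptotically exact when each $c_i$ is small compared with $C(S)$. Section 3 also gives polynomial-time versions.

**Theorem 2 (lower bound of 2).** There are unweighted set cover instances on which every $\gamma$-budget-balanced GSP mechanism in the opt-out model has $\gamma\ge2-O(n^{-1/2})$. Hence the optimal worst-case factor for unweighted set cover is exactly $2$.

For the next theorem, let $C^{[M]}$ be the cost function obtained by replacing each $j\in N$ by $M$ *clones of type $j$*. A set of clones costs as much as its set of types. Clones are co-located terminals in Steiner tree, duplicate elements in set cover, and parallel edges in vertex cover.

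**Theorem 3 (reduction to Moulin mechanisms).** Let $C$ be subadditive with $c_{\min}=\min_jc_j>0$. Let $0<\delta<1$ and $M\ge1+\sum_jc_j/(\delta^2c_{\min})$. Suppose $C^{[M]}$ has an $\alpha$-recovering, $\rho$-approximate GSP mechanism in either model. Then $C$ has a cross-monotonic, cost-recovering, $\sigma$-summable scheme with

$$\sigma=\frac{(1+\delta)^2}{1-\delta}\cdot\frac\rho\alpha .$$

The Moulin mechanism of this scheme is $1$-recovering and $\sigma$-approximate.

Both mechanisms in Theorem 3 are allowed to overcharge.

**Theorem 4 (efficiency lower bounds).** For each problem below there are instances with arbitrarily many players $n$ on which every $\alpha$-recovering, $\rho$-approximate GSP mechanism, in either model, satisfies:

1. $\rho/\alpha=\Omega(\log^2n)$ for Steiner tree, even on series-parallel graphs;
2. $\rho/\alpha=\Omega(n^{1/4})$ for unweighted set cover;
3. $\rho/\alpha=\Omega(n^{1/8})$ for unweighted vertex cover in multigraphs.

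By part 1, the $O(\log^2 n)$-approximate mechanisms for Steiner tree [JV, RS] and Steiner forest [CRS] are optimal up to constants among all GSP mechanisms that recover a constant fraction of the cost.

Parts 2 and 3 give an exponential separation from *weak* group-strategyproofness, which forbids only deviations that benefit every member strictly. Under that notion, all subadditive costs admit exact budget balance with $\rho=O(\log n)$ [BMS].

## 3. The mechanism: proof of Theorem 1

We sell the service to players one at a time, most expensive player first. We stop as soon as the money collected pays for everyone who is still interested, and serve those remaining players for free.

Splitting an ordered list into high and low payers is an idea from [IMM] and [BMST]. The new ingredient is the stopping test. It evaluates the true cost of the other players, but reserves the full amount $c_i$ for the current player regardless of her bid. This makes the test monotone.

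Number the players so that $c_1\ge\dots\ge c_n$, and fix $a\in[0,1]$. Define

$$w(P)=\sum_{j\in P}c_j+a\max_{j\in P}c_j,\qquad g(i,P,F)=w(P)-C(P\cup F)-c_i .$$

By the ordering, by (1), and by monotonicity of $C$, respectively,

$$g\text{ is nondecreasing in }i,\text{ nondecreasing in }P,\text{ and nonincreasing in }F. \tag{2}$$

**The mechanism on bids $b$.**

1. Set $P_1=\emptyset$. For $i=1,\dots,n$, let the offer $o_i$ be $(1+a)c_i$ if $P_i=\emptyset$, and $c_i$ otherwise. Set $P_{i+1}=P_i\cup\{i\}$ if $b_i\ge o_i$, and $P_{i+1}=P_i$ otherwise.
2. Let $F_i=\{j>i:b_j>0\}$. Let $\tau$ be the least $i\in\{1,\dots,n\}$ with $g(i,P_i,F_i)\ge0$, or $n+1$ if there is none.
3. Serve each $j\in P_\tau$ at price $o_j$. Serve each $j\in F_{\tau-1}$ at price $0$.

Payments of served players lie between $0$ and their bids, and any bid above $(1+a)c_i$ guarantees service. The served set is $S=P_\tau\cup F_{\tau-1}$ and the revenue is $R=w(P_\tau)$.

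### Group-strategyproofness

Let $v$ be the true values. Suppose a coalition changes the bids to $b$ and no member loses. Put $\tau=\tau(v)$ and $\tau'=\tau(b)$. Every player has nonnegative true utility under $b$: members do not lose, and non-members bid truthfully.

*Step 1: $P_j(b)\subseteq P_j(v)$ for all $j\le\tau'$.* This holds for $j=1$. Suppose it holds for some $j<\tau'$. Then $o_j(v)\le o_j(b)$. If $j\in P_{j+1}(b)$, then $j$ is served under $b$ at price $o_j(b)$. So $v_j\ge o_j(b)\ge o_j(v)$, and $j\in P_{j+1}(v)$.

*Step 2: $\tau'\ge\tau$.* Suppose instead that $\tau'\le i:=\tau-1$. Each $j\in F_i(v)$ has positive utility under truthful bidding. If $j$ is outside the coalition, then $b_j=v_j>0$. If $j$ is a member, she must still be served, and since $j>\tau'$ this requires $b_j>0$. Hence $F_i(v)\subseteq F_{\tau'}(b)$.

Step 1 gives $P_{\tau'}(b)\subseteq P_i(v)$. By (2),

$$g(i,P_i(v),F_i(v))\;\ge\;g(\tau',P_{\tau'}(b),F_{\tau'}(b))\;\ge\;0 .$$

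This contradicts the minimality of $\tau$.

*Step 3: nobody gains.* A player $j\ge\tau$ has truthful utility $\max(v_j,0)$, which is the most possible. A player $j<\tau$ has truthful utility $\max(v_j-o_j(v),0)$. Since $j<\tau'$, under $b$ she is either unserved or pays $o_j(b)\ge o_j(v)$.

### Budget balance

If $\tau\le n$, the stopping test and (1) give $R\ge C(P_\tau\cup F_\tau)+c_\tau\ge C(S)$. If $\tau=n+1$, then $S=P_\tau$ and $R\ge\sum_{j\in S}c_j\ge C(S)$.

For the upper bounds, put $P=P_\tau$. If $P=\emptyset$ then $R=0$, so assume $P\neq\emptyset$. Let $h=\max_{i\in P}c_i$, and note that $h\le C(S)$.

If $|P|=1$, then $R=(1+a)h\le C(S)+h$.

If $|P|\ge2$, let $j$ be the last player in $P$. Then $P\setminus\{j\}\subseteq P_{\tau-1}$ and $c_{\tau-1}\le c_j$. The test failed at $\tau-1$, so

$$R-c_j=w(P\setminus\{j\})\le w(P_{\tau-1})<C(P_{\tau-1}\cup F_{\tau-1})+c_{\tau-1}\le C(S)+c_j .$$

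Thus

$$R<C(S)+2c_j, \tag{3}$$

and the additive bound holds in both cases.

For the multiplicative bound, if $|P|\le2$ then $R\le(2+a)h\le(2+a)C(S)$. If $|P|\ge3$ then $R\ge(3+a)c_j$, and (3) gives $R<\frac{3+a}{1+a}C(S)$. With $a=\sqrt2-1$, both factors equal $1+\sqrt2$.

Finally, suppose $C$ is integer-valued with all $c_i=1$, and take $a=0$. Then $R$ is an integer, so the additive bounds give $R\le C(S)+1\le2C(S)$ whenever $P\ne\emptyset$. ∎

**Polynomial time.** Let $f\le C$ be monotone, subadditive and computable in polynomial time. Suppose a polynomial-time algorithm serves any $S$ at cost at most $\kappa f(S)$. Run the mechanism on the cost function $\kappa f$. Its revenue covers the cost of the computed solution and is at most $(1+\sqrt2)\kappa\,C(S)$.

Taking $f$ to be the standard LP relaxation gives polynomial-time GSP mechanisms with factor $2+2\sqrt2$ for weighted vertex cover and $O(\log n)$ for weighted set cover.

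**Zero prices are inessential.** For $\eta>0$, run the mechanism on the bids $b_i-\eta$ and add $\eta$ to each served player's payment. This shift preserves GSP and raises the revenue on any served set by at most $n\eta$. Every served player now pays a positive price, and a bid of $0$ refuses service.

## 4. A structural lemma

Fix a GSP mechanism in either model, and a number $H$ larger than every $b_i^*$.

By truthfulness, once the other bids are fixed, player $i$ pays the same amount whenever she is served. Call this amount her **threshold** $\theta_i(b)\in[0,H)$. It does not depend on $b_i$. She is served if $b_i>\theta_i(b)$ and unserved if $b_i<\theta_i(b)$. Her utility when $b$ is truthful is

$$u_i(b)=\max(b_i-\theta_i(b),0).$$

**Lemma 5.** Let $b$ and $b'$ differ only in coordinate $k$, and let $j\ne k$.

(a) If $k$ is served at both profiles or at neither, then $u_j(b)=u_j(b')$.

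(b) If $b_k=\theta_k(b)$, then $u_j(b)\ge u_j(b')$.

Moreover, each function $\theta_i$ takes finitely many values.

*Proof.* In both cases, when the true values are $b$, player $k$ loses nothing by reporting $b'_k$. Applying GSP to $\{j,k\}$ gives $u_j(b')\le u_j(b)$. In case (a), symmetry gives equality.

For finiteness, set $b_i=H$. For each $k\ne i$ in turn, replace $b_k$ by $H$ if $k$ is currently served. Otherwise replace it by $-1$, or by $0$ in the nonnegative model. This does not change whether $k$ is served. By (a), $u_i=H-\theta_i$ never changes, and we end at one of $2^{n-1}$ profiles. ∎

To **reset** player $k$ is to replace her bid by her current threshold. Call player $j$ **active** at $b$ if $b_j\ge\theta_j(b)$.

**Lemma 6.** A reset does not increase the threshold of any active player.

*Proof.* Let $k$ be reset at $b$, and let $j$ be active. The case $j=k$ is trivial. If $b_j>\theta_j(b)$, the claim follows from Lemma 5(b).

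So assume $b_j=\theta_j(b)=s$, and put $t=\theta_k(b)$. We write profiles as pairs (bid of $j$, bid of $k$), with all other bids fixed.

Suppose $\theta_j(s,t)>s$, and choose $x$ with $s<x<\theta_j(s,t)$. Player $j$ is unserved at both $(s,t)$ and $(x,t)$. Hence $u_j(x,t)=0$, and Lemma 5(a) gives $u_k(x,t)=u_k(s,t)=0$. In particular $\theta_k(x,t)\ge t$.

If $\theta_k(x,t)=t$, then Lemma 5(b) gives $u_j(x,t)\ge u_j(x,b_k)=x-s>0$, a contradiction.

Otherwise choose $y$ with $t<y<\theta_k(x,t)$. Player $k$ is unserved at both $(x,t)$ and $(x,y)$. So $u_k(x,y)=0$ and $u_j(x,y)=u_j(x,t)=0$. With true values $(x,y)$, let the two players report $(s,y)$. Player $j$ pays at most $s<x$ if served, so she does not lose. Player $k$ gains $y-t>0$. This contradicts GSP. ∎

**Lemma 7 (tie profile).** Fix a set $U$ of players and the bids of all players outside $U$. Among the profiles with these outside bids, exactly one profile $z$ satisfies $z_i=\theta_i(z)$ for all $i\in U$. For every profile $b$ with these outside bids:

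(a) $z_i\le\theta_i(b)$ for all $i\in U$;

(b) $u_e(z)\ge u_e(b)$ for all $e\notin U$.

We call $z$ the **tie profile** of $U$. The lemma is a form of conditions (a) and (b) of Fence Monotonicity [PV]. The proof below is different and does not need negative bids.

*Proof.* Start from any $b$ and reset the members of $U$ cyclically. A reset player becomes active, and by Lemma 6 active players stay active. So after the first round, the bids of $U$ can only decrease. They lie in a finite set, so the process stabilizes at a profile with $z_i=\theta_i(z)$ for all $i\in U$. By Lemma 5(b), the utility of a player outside $U$ never decreases during the process.

We prove uniqueness by induction on $|U|$, for all outside bids at once. The case $U=\emptyset$ is trivial. Suppose $z$ and $z'$ are two such profiles, with $z_k<z'_k$ for some $k\in U$.

In $z$, raise the bid of $k$ to $z'_k$. She now has positive utility. Run the process on $U\setminus\{k\}$. By induction it ends at $z'$, and the utility of $k$ stays positive. But $u_k(z')=0$, a contradiction.

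So the process ends at the same $z$ from every $b$, which proves (b). For (a), reset $i$ first. She is then active with threshold $\theta_i(b)$, and by Lemma 6 her threshold never increases afterwards. ∎

## 5. Proof of Theorem 2

Let $q\ge1$ and $k=q(q+1)$. The players form $k$ disjoint pairs, so $n=2k$. The available sets are the *transversals*, which contain exactly one player from each pair. Thus a nonempty set of players costs $2$ if it contains a whole pair, and $1$ otherwise.

Consider a $\gamma$-budget-balanced GSP mechanism in the opt-out model. If the players of $T$ bid $H$ and all others bid $-1$, then exactly $T$ is served. Let $\xi(i,T)$ be the payment of $i\in T$ at this profile.

**An inequality for one pair.** Fix a set $U$, and let all players outside $U$ bid $-1$. For $x\in U$, let $z^x$ be the tie profile of $U\setminus\{x\}$ when $x$ bids $H$. By Lemma 7(a), for $i\neq x$,

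$$z_i^x\le\xi(i,T)\quad\text{whenever }\{i,x\}\subseteq T\subseteq U. \tag{4}$$

For a pair $Q=\{x,y\}\subseteq U$ and $i\in U\setminus Q$, put $d_i^Q=\max(z_i^x,z_i^y)$. We claim that

$$C(Q)\le\xi(x,U)+\xi(y,U)+\sum_{i\in U\setminus Q}d_i^Q. \tag{5}$$

Let $b$ be the profile in which $x$ and $y$ bid $H$ and each $i\in U\setminus Q$ bids $d_i^Q$. Applying Lemma 7(a) to $z^x$ and to $z^y$ gives $d_i^Q\le\theta_i(b)$. So every $i\in U\setminus Q$ has utility zero at $b$.

With true values $b$, these players lose nothing by jointly lowering their bids to $z_i^y$. If they do so, $x$ pays $\theta_x(z^y)=z_x^y$. By GSP and (4), the payment of $x$ at $b$ is therefore at most $z_x^y\le\xi(x,U)$. The same argument applies to $y$. Everyone else pays at most her bid if served, and $R(b)\ge C(Q)$. This proves (5).

**Averaging.** Choose a uniformly random transversal $T$ and, independently, a uniformly random set $J$ of $q$ pairs. Let $U$ be the union of $T$ and the pairs in $J$. Given $U$, the transversal $T$ chooses uniformly and independently within each pair of $J$. For $i\in U$, define

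$$e_i=\mathbb E[\xi(i,T)\mid U,\ i\in T].$$

Fix $U$, a player $i\in U$ and $s\ge0$. Let $m_s\le q$ be the number of pairs $Q\in J$ with $i\notin Q$ and $d_i^Q>s$. Each such pair has a member $x$ with $z_i^x>s$. By (4), if $T$ contains any of these members, then $\xi(i,T)>s$. Hence

$$\Pr[\xi(i,T)>s\mid U,\ i\in T]\ge1-2^{-m_s}\ge\frac{m_s}{m_s+1}\ge\frac{m_s}{q+1}.$$

Integrating over $s$ gives $\sum_{Q\in J:\,i\notin Q}d_i^Q\le(q+1)e_i$. Now sum (5) over $Q\in J$. Since $\sum_{i\in U}\xi(i,U)\le2\gamma$, we get

$$2q\le2\gamma+(q+1)\sum_{i\in U}e_i .$$

Given $U$, a player in a pair of $J$ belongs to $T$ with probability $1/2$. Every other player of $U$ belongs to $T$ surely. As $J$ is independent of $T$,

$$\mathbb E\sum_{i\in U}e_i=\mathbb E\sum_{i\in T}\xi(i,T)\big(1+\mathbf 1[\text{the pair of }i\text{ is in }J]\big)\le\gamma\Big(1+\frac qk\Big).$$

Therefore $2q\le2\gamma+(q+2)\gamma$, that is, $\gamma\ge2q/(q+4)$. ∎

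**Monotonicity alone does not suffice in Theorem 1.** On the same players, let a set cost $1$ if it contains a whole pair, and $0$ otherwise. Take $U=N$. Applying (4) with $T=\{i,x\}$ shows that every $d_i^Q$ is $0$. Summing (5) over all pairs then gives $\gamma\ge n/2$.

## 6. Proof of Theorem 3

We use only nonnegative bids. One random clone of each type will bid a tiny positive amount, and the share of a type will be the sum of the tie bids of its other clones.

Set

$$E=\alpha\delta c_{\min},\qquad \varepsilon_j=\frac{E\,c_j}{\sum_i c_i}.$$

Then $\sum_j\varepsilon_j=E$, and the assumption on $M$ gives

$$\frac{\alpha c_j}{(M-1)\varepsilon_j}\le\delta. \tag{6}$$

For each type $j$, choose a **representative** clone $r_j$ uniformly and independently. Call the other clones **ordinary**. For $S\subseteq N$, let $U_S$ be the set of ordinary clones whose types lie in $S$. Let $z^S$ be the tie profile of $U_S$ for the following outside bids:

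- every representative $r_j$, for $j\in N$, bids $\varepsilon_j$;
- every ordinary clone outside $U_S$ bids $0$.

For $j\in S$, define

$$\chi_r(j,S)=\sum_{i\text{ ordinary of type }j}z_i^S,\qquad \bar\chi(j,S)=\mathbb E_r\,\chi_r(j,S).$$

### Cross-monotonicity

Let $S\subseteq T$. The profiles $z^S$ and $z^T$ agree outside $U_T$. By Lemma 7(a), $z_i^T\le\theta_i(z^S)=z_i^S$ for all $i\in U_S$. So each $\chi_r$ is cross-monotonic, and hence so is $\bar\chi$.

### Summability

Fix $r$ and an ordering $j_1,\dots,j_s$ of a nonempty set $S$. Put $S_t=\{j_1,\dots,j_t\}$. For $\lambda\in(0,1)$, define values $v$ as follows. An ordinary clone $i$ of type $j_t$ has value $\lambda z_i^{S_t}$. Each representative $r_j$ has value $\varepsilon_j$. All other values are $0$.

Thresholds take finitely many values. So, after excluding finitely many $\lambda$, we may assume that no positive value of an ordinary clone is a possible threshold.

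Start from the profile in which the representatives bid their values and all ordinary clones bid $0$. All ordinary clones have utility zero. Raise the ordinary clones of positive value to their values, one at a time, in order of increasing $t$.

When a clone $i$ of type $j_t$ is raised, the current profile agrees with $z^{S_t}$ outside $U_{S_t}$. By Lemma 7(a), her threshold is at least $z_i^{S_t}>v_i$. She is therefore unserved both before and after the change. By Lemma 5(a), no utility changes.

So all ordinary clones have utility zero at $v$. By the choice of $\lambda$, those with positive value are unserved. The social cost at $v$ is thus at least $\lambda\sum_t\chi_r(j_t,S_t)$.

Serving all clones of the types in $S$ has social cost at most $C(S)+E\le(1+\delta)C(S)$. Let $\lambda\to1$ and average over $r$ to obtain

$$\sum_t\bar\chi(j_t,S_t)\le\rho(1+\delta)C(S). \tag{7}$$

### Cost recovery

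Fix a nonempty $S$ and a type $j\in S$. We first show that

$$\Pr[r_j\text{ is unserved at }z^S]\le\frac{\bar\chi(j,S)}{(M-1)\varepsilon_j}. \tag{8}$$

Condition on all representatives except $r_j$. Let $y$ be the tie profile of $U_S\cup\{r_j\}$, with all remaining bids as in $z^S$. This set contains every clone of type $j$, so **$y$ does not depend on which clone is $r_j$**. Let $Y$ be the sum of $y_i$ over the $M$ clones of type $j$.

By Lemma 7(a), $y_i\le\theta_i(z^S)=z_i^S$ for every ordinary clone $i$ of type $j$. So the conditional expectation of $\chi_r(j,S)$ is at least $(M-1)Y/M$.

Suppose $y_{r_j}<\varepsilon_j$. In $y$, raise the bid of $r_j$ to $\varepsilon_j$. She now has positive utility, and the resulting profile agrees with $z^S$ outside $U_S$. By Lemma 7(b), she also has positive utility at $z^S$, so she is served there.

Thus $r_j$ can be unserved at $z^S$ only if $y_{r_j}\ge\varepsilon_j$. By Markov's inequality, this has conditional probability at most $Y/(M\varepsilon_j)$. Combining the two conditional bounds and averaging proves (8).

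Now let $B\subseteq S$ be the set of types whose representatives are unserved at $z^S$. The revenue at $z^S$ is at least $\alpha C(S\setminus B)$. It is at most the sum of all bids, which is $\chi_r(S;S)+E$. By (1),

$$\alpha C(S)\le\chi_r(S;S)+E+\alpha\sum_{j\in B}c_j .$$

Take expectations and apply (8) and (6). This gives $\alpha C(S)\le(1+\delta)\bar\chi(S;S)+E$. Since $E\le\alpha\delta C(S)$, the scheme

$$\chi=\frac{1+\delta}{\alpha(1-\delta)}\,\bar\chi$$

is cost-recovering. It is cross-monotonic, and it is $\sigma$-summable by (7).

### The Moulin mechanism

This last step is the standard argument of [RS]. Let $O$ be the output of the Moulin mechanism of $\chi$ on values $v\ge0$, and let $T$ be any set. Order $T$ by listing $O\cap T$ first, and then $T\setminus O$ in reverse order of removal. Let $T_i$ be the prefix ending at $i$.

Cross-monotonicity gives $\chi(i,O)\le\chi(i,T_i)$ for $i\in O\cap T$, and $v_i\le\chi(i,T_i)$ for $i\in T\setminus O$. Also $\chi(i,O)\le v_i$ for $i\in O\setminus T$. Since $C(O)\le\chi(O;O)$,

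$$C(O)+\sum_{i\notin O}v_i\le\sum_{i\in T}\chi(i,T_i)+\sum_{i\notin T}v_i\le\sigma C(T)+\sum_{i\notin T}v_i .$$

As $\sigma\ge1$, the mechanism is $\sigma$-approximate. ∎

## 7. Proof of Theorem 4

For each problem we construct a cost function $C$. The hard instance is $C^{[M]}$ with $M=1+\lceil9\sum_jc_j/c_{\min}\rceil$.

Theorem 3 with $\delta=1/3$ gives a cross-monotonic, cost-recovering, $\sigma$-summable scheme $\chi$ for $C$, where $\sigma=8\rho/(3\alpha)$. It remains to bound $\sigma$ from below. Summability and cross-monotonicity imply

$$\chi(X;S)\le\chi(X;X)\le\sigma C(X)\qquad\text{for }X\subseteq S. \tag{9}$$

### 7.1 Steiner tree

The construction of [RS] repeatedly replaces each edge by a very large number of parallel two-edge paths. We need a bound in terms of the total number of players, and we show that two paths suffice.

**The instance.** Start with an edge of length $1$, one of whose ends is the root. In round $\ell=1,\dots,h$, replace every edge $uv$ by two paths $u\,x\,v$ and $u\,x'\,v$, whose edges have length $2^{-\ell}$. The new vertices have *level* $\ell$. Place $m=4^h$ players at each vertex of levels $1,\dots,h$. The cost of a set of players is the minimum length of a tree connecting them to the root.

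There are at most $16^h$ players, and $2^{-h}\le c_j\le1$ for each. So the cloned instance has $n=2^{O(h)}$ players.

**A random path.** Start with the initial edge. In each round, replace each edge of the current path by one of its two replacement paths, uniformly and independently. Let $W_\ell$ be the chosen midpoints in round $\ell$, and let $V_\ell$ be the rejected ones. Each set has $2^{\ell-1}$ vertices. Put $W=\bigcup_\ell W_\ell$ and $V=\bigcup_\ell V_\ell$.

The final path connects $W$ to the root at cost $1$. In contrast, connecting $V$ costs at least $h/2$.

To see this, let $x\in V_\ell$ be a midpoint between $u$ and $v$. The edges descended from $ux$ and $xv$ form a subgraph attached to the rest of the graph only at $u$ and $v$. A path from $x$ to the root uses length at least $2^{-\ell}$ inside this subgraph. These subgraphs are edge-disjoint for distinct rejected vertices. So the cost is at least $\sum_\ell2^{\ell-1}2^{-\ell}=h/2$.

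**Random ranks.** Independently, rank the players at each vertex in uniformly random order. For a vertex set $X$, let $X^t$ consist of the first $t$ players at each vertex of $X$. Given the set of the first $t$ players at a vertex, the one of rank $t$ is uniform among them. Define

$$\lambda_s=\mathbb E\,\chi(W^s;W^s).$$

We apply summability to two orderings.

*First ordering.* Order $W^m$ by rank. The prefix ending at a player of rank $s$ lies in $W^s$. By cross-monotonicity, the players of rank $s$ contribute at least $\lambda_s/s$ in expectation. Since $C(W^m)\le1$,

$$\sigma\ge\sum_{s=1}^m\frac{\lambda_s}{s}. \tag{10}$$

*Second ordering.* Fix $s\le m$. Order $W^s$ by level, and by rank within each level. Write $W_{<\ell}=\bigcup_{k<\ell}W_k$. The prefix ending at a player of level $\ell$ and rank $t$ lies in $W_{<\ell}^s\cup W_\ell^t$. Hence

$$\sigma\ge\sum_{t=1}^s\frac1t\sum_{\ell=1}^h\mathbb E\,\chi\big(W_\ell^t;\;W_{<\ell}^s\cup W_\ell^t\big).$$

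The pairs $(W_{<\ell},W_\ell)$ and $(W_{<\ell},V_\ell)$ have the same distribution. So we may replace $W_\ell$ by $V_\ell$ in each term. By cross-monotonicity and cost recovery, the inner sum is then at least

$$\mathbb E\,\chi(V^t;\,W^s\cup V^t)\;\ge\;\mathbb E\big[C(W^s\cup V^t)-\chi(W^s;W^s)\big]\;\ge\;\frac h2-\lambda_s .$$

Thus

$$\sigma\ge\Big(\frac h2-\lambda_s\Big)\sum_{t=1}^s\frac1t. \tag{11}$$

If $\lambda_s\le h/4$ for some $s\in[2^h,4^h]$, then (11) gives $\sigma\ge(h^2\ln2)/4$. Otherwise (10) gives

$$\sigma\ge\frac h4\sum_{s=2^h}^{4^h}\frac1s\ge\frac{h^2\ln2}4 .$$

In both cases $\sigma=\Omega(\log^2n)$.

### 7.2 Set cover

This argument and the next adapt the random-set arguments of [IMM], with (9) in place of budget balance.

The players form a $k\times k$ grid. The available sets are the transversals, which contain one player from each row. Choose a uniformly random transversal $T$ and an independent uniformly random row $L$. Put $S=T\cup L$, so that $C(S)=k$.

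By (9), $\chi(T;S)\le\sigma$. For $x\in L$, let $T_x=(T\setminus L)\cup\{x\}$, so that $\chi(x,S)\le\chi(x,T_x)$. If $x$ is uniform in $L$, then $T_x$ is a uniform transversal and $x$ is a uniform member of it. So $\mathbb E\,\chi(x,T_x)\le\sigma/k$, and hence $\mathbb E\,\chi(L;S)\le\sigma$.

Cost recovery now gives $k\le2\sigma$. The cloned instance has $n=O(k^4)$ players, so $\sigma=\Omega(n^{1/4})$.

### 7.3 Vertex cover

The players are the edges of a complete bipartite graph with sides $A$ and $B$, where $|B|=d(d+1)$ and $|A|=|B|+d$. Choose a uniformly random $d$-subset $A_0\subseteq A$ and a uniformly random perfect matching between $A\setminus A_0$ and $B$. Let $S$ consist of $A_0\times B$ and the matching. Then $C(S)\ge d(d+1)$.

By (9), the edges of $A_0\times B$ have total share at most $\sigma d$ in $S$.

Fix $b\in B$, and let $a$ be its matched vertex. The star $(A_0\cup\{a\})\times\{b\}$ lies in $S$ and costs $1$. Given this star, the matching edge is uniform among its $d+1$ edges. By cross-monotonicity and (9), its expected share in $S$ is at most $\sigma/(d+1)$.

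Cost recovery gives $d(d+1)\le2\sigma d$. The cloned instance has $n=O(d^8)$ players, so $\sigma=\Omega(n^{1/8})$. ∎

## 8. What remains open

For general subadditive costs, the optimal budget-balance factor lies in $[2,\,1+\sqrt2]$, and we have not determined it. We also do not claim that the exponents $1/4$ and $1/8$ in Theorem 4 are tight.
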